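\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalise]{cleveref}

\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\wid}{\mathrm{wd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Values}{\textsc{Values}}
\newcommand{\Path}{\textsc{Path}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\crefname{fact}{Fact}{Facts}
\crefname{observation}{Observation}{Observations}

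\begin{document}

\title{Edit Distance in Almost Quadratic Time and Square-Root Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The edit distance and a longest common subsequence of two strings of length $n$ have been computable in $\Oh(n^2)$ time and $\Oh(n)$ space since the 1970s.
Under the Strong Exponential Time Hypothesis, the exponent of the running time cannot be improved.
We show that the exponent of the space bound can be halved at almost no cost in time.
Given read-only access to the strings, we solve both problems exactly and deterministically in $\Oh(n^{2+\eps})$ time and $\Ot(\sqrt n)$ space for every constant $\eps>0$, or in $n^{2+o(1)}$ time and $n^{1/2+o(1)}$ space.
The best published polynomial-time bound on the space, by Kiyomi et al.\ [IPL 2021], is $n^{1-o(1)}$, and it comes with $\Oh(n^3)$ time.
Our algorithm outputs an optimal alignment and supports arbitrary polynomially bounded weights.
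It also applies to dynamic time warping, the discrete Fr\'echet distance, and approximate pattern matching.

The algorithm replaces a row of the dynamic programming table with a sparse and coarse sample of the shortest-path tree.
The sampled paths cut the table into thin corridors, inside which forgotten values can be recomputed.
We move the sample across the table in a small number of long jumps.
Each jump is implemented by two nested divide-and-conquer searches over non-crossing paths, and the resulting subproblems are solved recursively.
\end{abstract}

\section{Introduction}\label{sec:introduction}
Edit distance is the standard first example of dynamic programming.
For two strings of length $n$, the algorithm of Wagner and Fischer~\cite{WF} fills a table with $\Oh(n^2)$ entries.
Two rows suffice to compute the distance, and Hirschberg~\cite{Hirschberg} showed that $\Oh(n)$ space is also enough to recover an optimal alignment.
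The same scheme computes a longest common subsequence (LCS), the dynamic time warping distance (DTW), and the discrete Fr\'echet distance.
Its running time is by now well understood.
Logarithmic factors can sometimes be saved~\cite{MP}, but an $\Oh(n^{2-\eps})$-time algorithm for any of these four problems would refute the Strong Exponential Time Hypothesis (SETH)~\cite{ABV,BI,Bringmann,BK}.
The linear space bound has no such justification.

For problems based on exact matching, linear working space has turned out to be unnecessary once the input can be read at will.
Pattern matching takes linear time and constant space~\cite{GS}.
Gawrychowski and Kociumaka~\cite{GK} gave a Monte Carlo algorithm that builds the sparse suffix tree of any $b$ suffixes in $\Oh(n)$ time and $\Oh(b)$ space, and they built an index for longest common extension queries within the same bounds.
Their results were later made Las Vegas~\cite{BGP} and, for $b\ge n^{\eps}$, deterministic~\cite{KS}.
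The aim of this line of work is to lower the space polynomially while keeping the running time of the best unrestricted algorithm.

For edit distance and LCS, the literature is far from this aim.
Evaluating the recurrence in a different order does not help, even with recomputation, because pebbling the table requires $\Omega(n)$ pebbles~\cite{Cook}.
Savitch's theorem~\cite{Savitch} gives $\Oh(\log^2 n)$ bits, but at the price of $n^{\Oh(\log n)}$ time.
If the distance is $d$, then $\Oh(n+d^2)$ time and $\Oh(d)$ space suffice~\cite{CGK}, which is no gain in the worst case.
Cheng et al.~\cite{CJLZ} gave small-space approximation algorithms and asked about exact computation in polynomial time and strongly sublinear space.
Kiyomi, Horiyama, and Otachi~\cite{KHO} then obtained $\Oh(n^3)$ time with $\Oh(n\log^{1.5}n/2^{\sqrt{\log n}})$ bits.
Recent papers~\cite{CDKMR,MK} still quote their result as the state of the art.

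\paragraph{Our contribution.}
We show that edit distance and LCS can be computed in strongly sublinear space \emph{in essentially optimal time}.
For every constant $\eps>0$, we give a deterministic algorithm that uses $\Oh(n^{2+\eps})$ time and $\Ot(\sqrt n)$ space.
With another choice of parameters, it uses $n^{2+o(1)}$ time and $n^{1/2+o(1)}$ space.
Under SETH, this running time is optimal up to the $n^{o(1)}$ factor even among algorithms with unlimited memory.

The algorithm works for any alignment graph with polynomially bounded integer weights (\cref{thm:main}).
It can output a shortest path as well as the entire last row of the table, although neither fits in its memory.
Hence the same bounds hold for weighted edit distance, DTW, the discrete Fr\'echet distance, and approximate pattern matching (\cref{cor:main}).
As an auxiliary result, we find a shortest path through $L$ Monge matrices of size $W\times W$ in $\Oh((LW)^{1+\eps})$ time and $L\log^{\Oh(1)}(LW)$ space, which is close to the size of the output.

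We do not know whether the overhead in time can be made polylogarithmic, or whether the space can be pushed below $\sqrt n$ at this running time.
Our method does not cover affine gap penalties.

\paragraph{Model.}
We work on a word RAM with $\Theta(\log n)$-bit words.
The input is read-only, the output is a write-only stream, and space is the number of words of working memory, including the recursion stack.
All weights are integers of absolute value $n^{\Oh(1)}$, and each can be computed from the input in constant time.
The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$; their exponent may depend on $\eps$.

\paragraph{Previous and our techniques.}
Kiyomi et al.~\cite{KHO} guess the block in which an optimal path crosses the middle row and recurse on both halves, passing on one block of values.
Trying all guesses multiplies the running time at every level, so the blocks must have almost linear size.
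To avoid this, we use the fact that shortest paths do not cross.
This fact underlies classical divide-and-conquer algorithms for cyclic alignment~\cite{FKU,Maes} and the Monge structure of alignment graphs~\cite{AALM}.
Chakraborty and Tewari~\cite{CT} used crossing paths to decide unweighted reachability in layered planar graphs in $\Oh(n^\eps)$ space and $n^{\Oh(1/\eps)}$ time.

Our starting point is a pair of ideas from sparse suffix tree construction~\cite{GK}: record a sparse tree only at block boundaries, and use one such tree to build the next.
We apply them to the shortest-path tree; no technical result of~\cite{GK} is needed.
We record a path only at every $\sqrt n$-th antidiagonal, so it takes $\Oh(\sqrt n)$ words.
Roughly $m$ paths suffice to split the relevant part of the table into \emph{corridors}, each with at most a $1/m$ fraction of the area.
The shortest path to any vertex of the current antidiagonal stays in one corridor, so it can be recomputed by solving a smaller problem.

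The difficulty is the running time, since every move of the current antidiagonal recomputes all corridors.
In \cref{sec:monge}, we therefore cross the table in only $k$ jumps, each over a strip with at most a $1/k$ fraction of the area.
A new sampled path consists of a path in an old corridor and a path through the strip.
Two nested searches, one over the targets and one over the old corridors, find all new paths while covering the strip only $\Oh(\log^2 n)$ times.
The resulting subproblems have two kinds of parts.
Parts inside strips are fairly large, but their total area is almost that of the table.
Parts inside old corridors have about $k$ times that total area, but each is tiny if $m\gg k$.
With $m=k^{1+1/\eps}$ and a polylogarithmic $k$, both kinds contribute little to the recurrence.
Finally, wherever a corridor becomes narrow, we store its values explicitly and cut the problem there.
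This prevents us from paying repeatedly for the long thin parts of a corridor.
In \cref{sec:alignment}, we apply the resulting algorithm to alignment graphs.

\section{Preliminaries}\label{sec:prelim}
We write $[i..j]$, $(i..j]$, and $(i..j)$ for intervals of integers.
Logarithms are binary.

\paragraph{Alignment graphs.}
An \emph{alignment graph} of order $n=\max(n_1,n_2)\ge 1$ has vertex set $[0..n_1]\times[0..n_2]$.
It has weighted edges into $(p,q)$ from $(p-1,q)$, $(p,q-1)$, and $(p-1,q-1)$, whenever these vertices exist.
For strings $S$ and $T$ of lengths $n_1$ and $n_2$, let the three weights be the costs of deleting $S[p]$, inserting $T[q]$, and aligning $S[p]$ with $T[q]$.
Then the edit distance is the distance from $(0,0)$ to $(n_1,n_2)$, and shortest paths correspond to optimal alignments.

\begin{lemma}[Hirschberg~\cite{Hirschberg}]\label{lem:hirschberg}
A shortest path from $(0,0)$ to $(n_1,n_2)$ in an alignment graph of order $n$ can be computed in $\Oh(n^2)$ time and $\Oh(n)$ space.
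The same holds if the diagonal edges are absent.
\end{lemma}

\paragraph{Monge graphs and corridors.}
A \emph{Monge graph} consists of layers $0,\ldots,L$, each with vertices $0,\ldots,W-1$, and of integer matrices $M_1,\ldots,M_L$ such that
\[ M_t(u,v)+M_t(u',v')\le M_t(u,v')+M_t(u',v)\qquad\text{whenever $u\le u'$ and $v\le v'$.} \]
The entry $M_t(u,v)$ is the cost of moving from vertex $u$ of layer $t-1$ to vertex $v$ of layer $t$.
A \emph{path} on layers $[i..j]$ is any sequence $x=(x_i,\ldots,x_j)$ of vertices.
We compare paths coordinatewise, and we write $x\wedge y$ and $x\vee y$ for the coordinatewise minimum and maximum.

A \emph{corridor} is a product $X=X_i\times\cdots\times X_j$ of non-empty intervals of vertices.
Its \emph{length} is $j-i$, and $X[i..t]$ denotes its restriction to layers $[i..t]$.
Its least and greatest paths are its \emph{lower} and \emph{upper boundary}.
The corridor with boundaries $x\le y$ is denoted $\langle x,y\rangle$, and we write $\langle x,y\rangle\preceq\langle x',y'\rangle$ if $x\le x'$ and $y\le y'$.
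The \emph{width} of $X$ on a set $U$ of layers is $\wid_U(X)=\sum_{t\in U}(|X_t|-1)$.
The \emph{area} of $X$ is its width on the \emph{inner} layers $(i..j)$.

A sequence of corridors is \emph{stacked} if the upper boundary of each is at most the lower boundary of the next.
Such a sequence is increasing with respect to $\preceq$.

\begin{observation}\label{obs:stacked}
The total width on $U$ of stacked corridors contained in $X$ is at most $\wid_U(X)$.
\end{observation}

\paragraph{Optimal paths.}
Given an \emph{initial vector} $g$ that assigns integers to vertices of layer $i$, we set
\[ \cost(x)=g(x_i)+\sum_{t=i+1}^{j}M_t(x_{t-1},x_t). \]
The following is a special case of the theory of submodular functions on lattices.

\begin{fact}[Topkis~\cite{Topkis}]\label{fct:opt}
Let $X$ and $Y$ be corridors on the same layers, with a common initial vector.
\begin{enumerate}[(a)]
\item\label{it:least} Among the minimum-cost paths of $X$, there is a least one. We denote it by $\opt(X)$.
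\item\label{it:restrict} If $\opt(X)\in Y\sub X$, then $\opt(Y)=\opt(X)$.
\item\label{it:monotone} If $X\preceq Y$, then $\opt(X)\le\opt(Y)$.
\end{enumerate}
\end{fact}
\begin{proof}
Any two paths satisfy $\cost(x\wedge y)+\cost(x\vee y)\le\cost(x)+\cost(y)$.
Indeed, the terms with $g$ coincide, and the terms with $M_t$ either coincide or form the Monge inequality.
Thus, the minimum-cost paths of $X$ are closed under $\wedge$, which gives (\ref{it:least}).
In (\ref{it:restrict}), every minimum-cost path of $Y$ is also one of $X$.
For (\ref{it:monotone}), let $x=\opt(X)$ and $y=\opt(Y)$.
We have $x\vee y\in Y$, so $\cost(x\vee y)\ge\cost(y)$, and hence $\cost(x\wedge y)\le\cost(x)$.
Since $x\wedge y\in X$, this implies $x\le x\wedge y\le y$.
\end{proof}

For a fixed corridor $X$ on $[i..j]$, a fixed initial vector, and $v\in X_t$, we define
\[ \pi_t(v)=\opt(X_i\times\cdots\times X_{t-1}\times\{v\})\qquad\text{and}\qquad d_t(v)=\cost(\pi_t(v)). \]
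These paths form a non-crossing forest.

\begin{fact}\label{fct:forest}
Let $i\le t\le t'\le j$.
\begin{enumerate}[(a)]
\item\label{it:order} If $u,v\in X_t$ and $u\le v$, then $\pi_t(u)\le\pi_t(v)$.
\item\label{it:parts} If $x=\pi_{t'}(v)$, then $(x_i,\ldots,x_t)=\pi_t(x_t)$. Moreover, $(x_t,\ldots,x_{t'})$ is the optimum of $X_t\times\cdots\times X_{t'-1}\times\{v\}$ with initial vector $d_t$.
\end{enumerate}
\end{fact}
\begin{proof}
Part (\ref{it:order}) follows from \cref{fct:opt}(\ref{it:monotone}).
For (\ref{it:parts}), the prefix of $x$ has minimum cost among the paths ending at $x_t$, since otherwise we could improve $x$.
Replacing it with $\pi_t(x_t)$ gives a minimum-cost path that is at most $x$, hence equal to $x$.
With initial vector $d_t$, the minimum-cost paths from layer $t$ to $v$ are exactly the suffixes of the minimum-cost paths from layer $i$ to $v$.
The suffix of $x$ is the least of them.
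\end{proof}

\section{Shortest Paths in Monge Graphs}\label{sec:monge}
In this section, we compute optimal paths in time almost linear in the area of a corridor, without ever storing the costs for a whole layer.
\Cref{sec:narrow} reduces the problem to corridors that are wide throughout, and \cref{sec:chains} handles monotone families of subproblems.
The main step, in \cref{sec:covers}, reduces a wide corridor to corridors of smaller area.
We analyze the recursion in \cref{sec:sum}.

Let $\lambda=\ceil{\log(LW)}+2$, and fix an integer $w\ge 1$.
An interval is \emph{narrow} if it has at most $w$ vertices and \emph{wide} otherwise.
The matrices are accessed only through the following operation.
A \emph{transition} receives a layer $t$, narrow intervals $I$ and $J$, and a vector $g$ on $I$.
For each $v\in J$, it returns $\min_{u\in I}(g(u)+M_t(u,v))$ and the smallest $u$ attaining the minimum.
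We assume that a transition takes $\Oh(Q)$ time, where $Q\ge w$, and $\Oh(w)$ space.

An \emph{instance} is a corridor $X$ on layers $[i..j]$, $i<j$, such that $X_i$ and $X_j$ are narrow, together with an explicit initial vector on $X_i$.
We consider two tasks:
\begin{itemize}
\item \Values{} returns $d_j(v)$ for all $v\in X_j$;
\item \Path{} requires $|X_j|=1$ and returns $\opt(X)$ with its cost.
\end{itemize}
For an instance of length one, either task is a single transition.

\subsection{Narrow Layers}\label{sec:narrow}
An instance is \emph{simple} if all its inner intervals are wide.
Cutting an arbitrary instance at its narrow layers yields simple \emph{pieces}, where consecutive pieces share one layer.
Their areas sum to at most the area of the instance.

\begin{lemma}\label{lem:narrow}
Either task on an instance of length $\ell$ reduces to at most $\lambda$ tasks on each of its pieces, where the last interval of a piece may be replaced with one of its vertices.
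Excluding these tasks, the reduction takes $\Oh(\lambda\ell w)$ time and $\Oh(\ell+\lambda w)$ space.
\end{lemma}
\begin{proof}
Let $i=t_0<\cdots<t_s=j$ be the narrow layers.
Calling \Values{} on a piece with initial vector $d_{t_\alpha}$ yields $d_{t_{\alpha+1}}$.
Thus, \Values{} needs one pass over the pieces.

For \Path{}, we use a recursion in the manner of Hirschberg.
A call receives indices $\alpha<\beta$, the vector $d_{t_\alpha}$, and a vertex $v\in X_{t_\beta}$.
It computes the part of $\pi_{t_\beta}(v)$ on layers $[t_\alpha..t_\beta]$.
If $\beta=\alpha+1$, then by \cref{fct:forest}(\ref{it:parts}) this is a \Path{} task on one piece.
Otherwise, we set $\gamma=\floor{(\alpha+\beta)/2}$ and compute $d_{t_\gamma}$ from $d_{t_\alpha}$ as above.
We recurse on $(\gamma,\beta)$ with target $v$, which reveals the vertex $u$ of the path in layer $t_\gamma$.
Then we recurse on $(\alpha,\gamma)$ with target $u$.
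By \cref{fct:forest}(\ref{it:parts}), the two results form the required path.
The total cost is returned by the task on the last piece.

The recursion has at most $\lambda$ levels.
Each level uses every piece at most once and keeps $\Oh(1)$ vectors on the stack.
The path is written to a single array.
\end{proof}

\subsection{Chains of Corridors}\label{sec:chains}
If the optima of several corridors are known to be ordered, each computed optimum restricts the search for the others.
This is the usual divide-and-conquer method for non-crossing paths~\cite{FKU,Maes} and monotone matrices~\cite{SMAWK}.
We need it in the following form.

\begin{lemma}\label{lem:chain}
Let $Z^1\preceq\cdots\preceq Z^r$, $r\le 2W$, be \Path{} instances of length $\ell$ with a common initial vector, each of which can be generated in $\Oh(\ell+w)$ time.
Suppose that their intervals coincide on a set $U$ of inner layers.
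Then $\opt(Z^1),\ldots,\opt(Z^r)$ and their costs can be listed in this order using one \Path{} task for each $c\in[1..r]$, on a corridor $\tilde Z^c\sub Z^c$, so that
\[ \sum_{c=1}^r\wid_U(\tilde Z^c)\le\lambda\cdot\wid_U(Z^1). \]
Excluding these tasks, this takes $\Oh(r(\ell+w))$ time and $\Oh(\lambda\ell+w)$ space.
\end{lemma}
\begin{proof}
By \cref{fct:opt}(\ref{it:monotone}), the optima form a non-decreasing sequence.
A recursive call receives a range of indices and two vectors $x\le y$ on $U$ that enclose the optima of all indices in the range.
Initially, $x$ and $y$ are the common boundaries on $U$.
For the median index $c$, we obtain $\tilde Z^c$ from $Z^c$ by replacing its intervals on $U$ with those between $x$ and $y$.
By \cref{fct:opt}(\ref{it:restrict}), a \Path{} task on $\tilde Z^c$ returns $\rho=\opt(Z^c)$.
We recurse on the smaller indices with bounds $x$ and $\rho$, report $\rho$, and recurse on the larger indices with bounds $\rho$ and $y$.
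The widths on $U$ of the two recursive calls add up to that of their parent, and there are at most $\floor{\log r}+1\le\lambda$ levels.
\end{proof}

\subsection{Construction of Covers}\label{sec:covers}
Throughout this subsection, $X$ is a simple instance on $[i..j]$ with length $\ell\ge 2$ and area $A$.
The paths $\pi_t(v)$ refer to this instance.
We use two integer parameters $k,m\ge 4$.

First, we choose \emph{borders} $i=t_0<\cdots<t_s=j$ greedily.
Given a border $t$, the next border is the first inner layer $t'>t$ with $\wid_{(t..t']}(X)>A/k$, or $j$ if there is no such layer.
The layers strictly between two consecutive borders form a \emph{strip}.
There are $s\le k$ strips, and $X$ has width at most $A/k$ on each.
The borders themselves may be arbitrarily wide.

For a corridor $C\sub X[i..t]$, let $\|C\|$ be its width on $(i..t]\setminus\{j\}$.
Note that $\|X[i..t]\|\le A$.
A \emph{cover} of layer $t$ is a stacked sequence of $r\le m\lambda$ corridors $C^1,\ldots,C^r\sub X[i..t]$ such that:
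\begin{enumerate}[(i)]
\item their last intervals $C^1_t,\ldots,C^r_t$ partition $X_t$;
\item\label{it:contains} $\pi_t(v)\in C^c$ for every $c$ and every $v\in C^c_t$;
\item $\|C^c\|\le A/m$ for every $c$.
\end{enumerate}
A cover occupies $\Oh(m\lambda\ell)$ words.
The single corridor $X_i$ is a cover of layer $i$.

Now, let $t<t'$ be consecutive borders, let $U=(t..t')$ be the strip between them, and suppose that a cover of layer $t$ is given.
We first show how to compute one path to layer $t'$.
For a corridor $B\sub X[i..t']$, let $\nu(B)$ be the number of intervals $C^c_t$ that intersect $B_t$.

\begin{lemma}\label{lem:target}
Given $v\in X_{t'}$ and a corridor $B\sub X[i..t']$ containing $\pi_{t'}(v)$, we can compute $\pi_{t'}(v)$ and its cost using $\nu(B)$ \Path{} tasks.
The area of each task has the form $y+z$ with $0\le y\le A/m$ and $0\le z\le\wid_U(B)$, and the values $z$ sum to at most $\lambda\cdot\wid_U(B)$.
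\end{lemma}
\begin{proof}
The indices $c$ with $C^c_t\cap B_t\ne\emptyset$ form a range, which we locate by binary search.
For each of them, let
\[ Z^c=C^c\times B_{t+1}\times\cdots\times B_{t'-1}\times\{v\}. \]
This is a \Path{} instance because its first interval is contained in $X_i$.
Since the cover is stacked, the corridors $Z^c$ are increasing with respect to $\preceq$.
They coincide on $U$, and there are at most $W$ of them, so \cref{lem:chain} lists their optima.
We return the optimum of minimum cost, choosing the smallest $c$ in case of a tie.

To see that this is correct, let $x=\pi_{t'}(v)$, and let $c$ be such that $x_t\in C^c_t$.
This index belongs to the range because $x_t\in B_t$.
By \cref{fct:forest}(\ref{it:parts}) and property~(\ref{it:contains}), the prefix of $x$ up to layer $t$ lies in $C^c$.
Thus, $x\in Z^c$, and \cref{fct:opt}(\ref{it:restrict}) gives $\opt(Z^c)=x$.
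Every other candidate is a path of $X[i..t']$ ending at $v$, so it costs at least as much as $x$.
A candidate with a smaller index has a smaller vertex in layer $t$.
It must cost strictly more, since $x$ is the least minimum-cost path.

For the task on $\tilde Z^c$, let $y$ and $z$ be the widths of $\tilde Z^c$ on $(i..t]$ and on $U$, respectively.
Then $y\le\|C^c\|\le A/m$, and the bounds on $z$ follow from $\tilde Z^c\sub Z^c$ and \cref{lem:chain}.
\end{proof}

Next, we choose the targets so that the paths leading to them form a new cover.

\begin{lemma}\label{lem:advance}
Given a cover of layer $t$, we can construct a cover of layer $t'$ using at most $4m\lambda^2$ \Path{} tasks.
The area of each task has the form $y+z$ with $0\le y\le A/m$ and $0\le z\le A/k$, and the values $z$ sum to at most $2\lambda^2\cdot\wid_U(X)$.
\end{lemma}
\begin{proof}
With an interval $[\alpha..\beta]\sub X_{t'}$, we associate the corridor $\langle\pi_{t'}(\alpha),\pi_{t'}(\beta)\rangle$.
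By \cref{fct:forest}(\ref{it:order}), it contains $\pi_{t'}(v)$ for all $v\in[\alpha..\beta]$, and the corridors of disjoint intervals, listed in increasing order, are stacked.

We start from the interval $X_{t'}$, whose corridor we obtain by applying \cref{lem:target} twice with $B=X[i..t']$.
Then we proceed recursively.
Let $B$ be the corridor of the current interval $[\alpha..\beta]$.
If $\|B\|\le A/m$, we append $B$ to the new cover.
Otherwise, $\alpha<\beta$, and we \emph{split} the interval into $[\alpha..\gamma]$ and $[\gamma+1..\beta]$, where $\gamma=\floor{(\alpha+\beta)/2}$.
The missing boundaries $\pi_{t'}(\gamma)$ and $\pi_{t'}(\gamma+1)$ lie in $B$, so we compute them by applying \cref{lem:target} twice with this corridor.

Splits occur on at most $\ceil{\log W}\le\lambda-2$ levels of the recursion.
On a single level, the split corridors are stacked and satisfy $\|B\|>A/m$.
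By \cref{obs:stacked}, there are fewer than $m$ of them.
Hence, we append at most $m\lambda$ corridors, and they form a cover.

To count the tasks, we group the corridors $B$ passed to \cref{lem:target} by level, with one additional group for $X[i..t']$.
There are at most $\lambda$ groups.
Each consists of at most $m$ stacked corridors, and each corridor is used twice.
Within a group, the last interval $C^c_t$ met by one corridor does not come after the first one met by the next corridor.
Together with \cref{obs:stacked}, this shows that every group satisfies
\[ \sum_B\nu(B)\le m\lambda+m\le 2m\lambda\qquad\text{and}\qquad\sum_B\wid_U(B)\le\wid_U(X)\le A/k. \]
The claimed bounds now follow from \cref{lem:target}.
\end{proof}

\begin{corollary}\label{cor:sweep}
Either task on a simple instance of length $\ell\ge2$ and area $A$ reduces to at most $5km\lambda^2$ tasks on instances of length at most $\ell$.
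The area of each of them has the form $y+z$ with $0\le y\le A/m$ and $0\le z\le A/k$, and the values $z$ sum to at most $2\lambda^2A$.
Excluding these tasks, the reduction takes $\Oh(km\lambda^3\ell w)$ time and $\Oh(m\lambda\ell+w)$ space.
\end{corollary}
\begin{proof}
We apply \cref{lem:advance} to the strips from left to right, keeping only the two most recent covers.
The widths of $X$ on the strips sum to at most $A$.
For \Path{}, the last application computes the path to the only vertex of $X_j$, along with its cost.
For \Values{}, we additionally call \Values{} on each of the at most $m\lambda$ corridors $C^c$ of the final cover.
Such a corridor is an instance of area $\|C^c\|\le A/m$, so we can take $z=0$.
By property~(\ref{it:contains}), the call returns $d_j(v)$ for all $v\in C^c_j$.

Preparing a task, including the binary search and the computation of widths, takes $\Oh(\ell+w+\lambda)$ time.
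Apart from the two covers, we store $\Oh(1)$ vectors of size $w$ and the stacks of \cref{lem:chain,lem:advance}, which hold $\Oh(\lambda)$ paths.
\end{proof}

\subsection{Summary}\label{sec:sum}
The algorithm alternates between \cref{lem:narrow} and \cref{cor:sweep}.
It remains to choose $k$ and $m$.

\begin{theorem}\label{thm:monge}
Let $h\le\lambda^{1/3}$ be a positive integer.
On an instance of length $\ell$ and area $A$, the tasks \Values{} and \Path{} can be solved deterministically in
\[ \lambda^{\Oh(h^2)}\cdot Q\cdot\big((A/w)^{1+1/h}+\ell\big)\ \text{ time and }\ \lambda^{\Oh(h^2)}\cdot\ell+\Oh(\lambda^2w)\ \text{ space.} \]
\end{theorem}
\begin{proof}
We set $\delta=1/h$, $k=(28\lambda^3)^h$, and $m=k^{h+1}$, so that
\[ k^\delta=28\lambda^3\qquad\text{and}\qquad k/m^\delta=k^{-\delta}. \]
Both parameters are $\lambda^{\Oh(h^2)}$ and have $\Oh(\lambda)$ bits.
We measure time in units of $Q$ and write $a=A/w$.
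We claim that a simple instance of length at least two is solved in at most $Ka^{1+\delta}$ units, where $K=\kappa\cdot km\lambda^3$ for a sufficiently large constant $\kappa$.

Consider first an arbitrary instance whose pieces of length at least two satisfy the claim.
A piece of length one takes $\Oh(1)$ units, and the function $a\mapsto a^{1+\delta}$ is superadditive.
Thus, by \cref{lem:narrow}, the instance is solved in at most
\begin{equation}\label{eq:general}
\lambda Ka^{1+\delta}+\Oh(\lambda\ell)
\end{equation}
units, where the hidden constant does not depend on $\kappa$.
In particular, the claim implies the time bound of the theorem.

We prove the claim by induction on $A$.
All $\ell-1$ inner intervals of a simple instance are wide, so $A\ge(\ell-1)w$.
For $\ell\ge2$, this gives $a\ge1$ and $\ell\le2a$.
The tasks produced by \cref{cor:sweep} have areas at most $A/m+A/k\le A/2$, so \eqref{eq:general} applies to each of them.
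Summing over these tasks and using $(y+z)^{1+\delta}\le2(y^{1+\delta}+z^{1+\delta})$, we obtain
\[ \sum(y+z)^{1+\delta}\le 2\cdot5km\lambda^2\Big(\frac Am\Big)^{1+\delta}+2\cdot2\lambda^2A\Big(\frac Ak\Big)^{\delta}
=\frac{14\lambda^2}{k^\delta}A^{1+\delta}=\frac{A^{1+\delta}}{2\lambda}. \]
Hence, the first terms of \eqref{eq:general} add up to at most $\frac12Ka^{1+\delta}$.
The second terms and the work of the reduction itself add up to $\Oh(km\lambda^3\ell)=\Oh(km\lambda^3a)$ units.
This is at most $\frac12Ka^{1+\delta}$ if $\kappa$ is large enough, which proves the claim.

The area at least halves between nested applications of \cref{cor:sweep}, and it is initially at most $LW$.
Thus, $\Oh(\lambda)$ reductions are active at any moment.
Each of them takes $\Oh(m\lambda\ell+\lambda w)$ space.
\end{proof}

For $w=1$, a transition reads a single matrix entry.
Choosing a constant $h>1/\eps$ then gives the auxiliary result stated in \cref{sec:introduction}.
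We conclude by allowing the last interval to be wide.

\begin{corollary}\label{cor:row}
Let $X$ be a corridor on $[i..j]$ of length $\ell\ge1$ and area $A$, with an initial vector on a narrow interval $X_i$.
The values $d_j(v)$ can be listed for increasing $v\in X_j$ in
$\lambda^{\Oh(h^2)}\cdot Q\cdot\big((A/w)^{1+1/h}+\ell\ceil{|X_j|/w}\big)$
time and in the space of \cref{thm:monge}.
\end{corollary}
\begin{proof}
We partition $X_j$ into $\ceil{|X_j|/w}$ narrow intervals.
\Cref{lem:chain}, with $U=(i..j)$, lists the paths $\pi_j(\alpha)$ and $\pi_j(\beta)$ for the consecutive intervals $[\alpha..\beta]$.
As soon as both paths of an interval are known, we call \Values{} on $\langle\pi_j(\alpha),\pi_j(\beta)\rangle$.
By \cref{fct:forest}(\ref{it:order}), this returns $d_j(v)$ for all $v\in[\alpha..\beta]$.
There are $3\ceil{|X_j|/w}$ tasks, each of area at most $A$.
Their total area is at most $(\lambda+1)A$ by \cref{lem:chain,obs:stacked}, so the bounds follow from \cref{thm:monge}.
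\end{proof}

\section{Sequence Alignment}\label{sec:alignment}
To apply \cref{thm:monge}, we keep every $\tau$-th antidiagonal of the table as a layer and set $w=\tau$.
A path then occupies $\Oh(n/\tau)$ words and a vector occupies $\Oh(\tau)$ words, which is balanced for $\tau\approx\sqrt n$.
A transition amounts to running the textbook algorithm on $\Oh(\tau^2)$ entries.

Two details need care.
Diagonal edges skip antidiagonals, and not every pair of vertices in consecutive layers is connected.
In \cref{sec:lattice}, we consider graphs without diagonal edges and deal with unconnected pairs by a penalty that preserves the Monge inequality.
In \cref{sec:final}, we restore the diagonal edges and derive the main results.

\subsection{Coarse Lattices}\label{sec:lattice}
A \emph{lattice} of depth $N$ has vertices $(e,x)$ with \emph{level} $e\in[0..N]$ and \emph{position} $x\in\mathbb Z$.
For $e<N$, edges lead from $(e,x)$ to $(e+1,x)$ and to $(e+1,x+1)$.
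Their weights are integers of absolute value at most $\mu=N^{\Oh(1)}$, computable in constant time.
For $x\in[0..N]$, let $\dist(x)$ be the distance from $(0,0)$ to $(N,x)$.

We set $\tau=\ceil{\sqrt N}$, $L=\ceil{N/\tau}$, $W=N+1$, and $\Lambda=2N\mu+1$.
The \emph{coarse lattice} has layers $0,\ldots,L$ with vertices $[0..N]$, where layer $t$ represents level $e_t=\min(t\tau,N)$.
Its matrices are
\[ M_t(u,v)=\min_P\big(\mathrm{weight}(P)+\Lambda\cdot|v-\mathrm{end}(P)|\big). \]
Here, $P$ ranges over the lattice paths from $(e_{t-1},u)$ to level $e_t$, and $\mathrm{end}(P)$ is the final position of~$P$.
These matrices are never stored.

\begin{lemma}\label{lem:monge}
The coarse lattice is a Monge graph.
\end{lemma}
\begin{proof}
Let $u\le u'$ and $v\le v'$.
Let $P$ attain $M_t(u,v')$ and end at position $y'$, and let $P'$ attain $M_t(u',v)$ and end at position $y$.
Positions grow by $0$ or $1$ in each step.
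Thus, a path that is strictly below the other before a step is not above it after the step.
Consequently, in every step the pointwise minimum and maximum of $P$ and $P'$ use the same two edges as $P$ and $P'$.
They are therefore lattice paths with the same total weight.
They lead from $u$ to $\min(y,y')$ and from $u'$ to $\max(y,y')$, respectively.
Since $v\le v'$, we also have
\[ |v-\min(y,y')|+|v'-\max(y,y')|\le|v-y|+|v'-y'|. \]
Hence, $M_t(u,v)+M_t(u',v')\le M_t(u,v')+M_t(u',v)$.
\end{proof}

Let $X$ be the corridor with $X_0=\{0\}$ and $X_t=[0..N]$ for $t\ge1$, and let $g(0)=0$.

\begin{lemma}\label{lem:exact}
For every $v\in[0..N]$, we have $d_L(v)=\dist(v)$.
Moreover, if $x=\pi_L(v)$, then some shortest lattice path from $(0,0)$ to $(N,v)$ visits all vertices $(e_t,x_t)$.
\end{lemma}
\begin{proof}
A lattice path from $(0,0)$ to $(N,v)$ only visits positions in $[0..N]$.
Restricting it to the levels $e_t$ gives a path of $X$ whose cost is at most its weight.
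Thus, $d_L(v)\le\dist(v)\le N\mu$.
Conversely, consider lattice paths attaining the entries $M_t(x_{t-1},x_t)$.
They have $N$ edges in total.
If one of them did not end at its target $x_t$, then $d_L(v)\ge\Lambda-N\mu>N\mu$, a contradiction.
Hence, they concatenate into a lattice path of weight $d_L(v)$.
\end{proof}

\begin{lemma}\label{lem:transition}
For $w=\tau$, a transition in the coarse lattice takes $\Oh(\tau^2)$ time and $\Oh(\tau)$ space.
\end{lemma}
\begin{proof}
Paths that start in $I$ at level $e_{t-1}$ can reach at most $2\tau$ positions on each level up to $e_t$.
We process these levels in order and keep only the last two.
For each reachable vertex, we compute the lexicographically smallest pair $(g(u)+\mathrm{weight}(P),u)$ over all $u\in I$ and all paths $P$ from $(e_{t-1},u)$ to that vertex.
This takes constant time per vertex, given the pairs of its predecessors.
Let $(f_y,u_y)$ be the pair obtained for $(e_t,y)$.
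For each $v\in J$, we return the smallest of the $\Oh(\tau)$ pairs $(f_y+\Lambda|v-y|,u_y)$.
\end{proof}

\begin{theorem}\label{thm:lattice}
Let $h\le(\log N)^{1/3}$ be a positive integer.
In a lattice of depth $N$, we can output the values $\dist(0),\ldots,\dist(N)$, as well as a shortest path from $(0,0)$ to any given vertex $(N,v)$ with $v\in[0..N]$, using $N^{2+1/h}(\log N)^{\Oh(h^2)}$ time and $\sqrt N(\log N)^{\Oh(h^2)}$ space.
\end{theorem}
\begin{proof}
We use the coarse lattice with $w=\tau$.
Here, $\log N\le\lambda=\Oh(\log N)$, and $Q=\tau^2=\Oh(N)$ by \cref{lem:transition}.
The corridor $X$ has length $L=\Oh(\sqrt N)$ and area $A\le LN$, so both $A/w$ and $L\ceil{|X_L|/w}$ are $\Oh(N)$.
By \cref{lem:monge,lem:exact}, \cref{cor:row} lists the distances within the claimed bounds.

To output a path, we compute $x=\pi_L(v)$ using \cref{thm:monge}.
For $t=1,\ldots,L$, we then output a shortest lattice path from $(e_{t-1},x_{t-1})$ to $(e_t,x_t)$.
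The paths between these two vertices form a rectangular grid with sides at most $\tau$, so \cref{lem:hirschberg} finds one in $\Oh(\tau^2)$ time and $\Oh(\tau)$ space.
By \cref{lem:exact}, their concatenation is a shortest path.
\end{proof}

\subsection{Almost Quadratic Time and Square-Root Space}\label{sec:final}
It remains to draw an alignment graph inside a lattice.

\begin{theorem}\label{thm:main}
Consider an alignment graph of order $n$, and let $h\le(\log n)^{1/3}$ be a positive integer.
A deterministic algorithm outputs a shortest path from $(0,0)$ to $(n_1,n_2)$, and the distances from $(0,0)$ to $(n_1,0),\ldots,(n_1,n_2)$, using
\[ n^{2+1/h}(\log n)^{\Oh(h^2)}\ \text{ time and }\ \sqrt n\,(\log n)^{\Oh(h^2)}\ \text{ space.} \]
\end{theorem}
\begin{proof}
Let $N=2n_1+2n_2$.
We write $[p,q]$ for the lattice vertex $(p+q,q)$, so that lattice edges increment either $p$ or $q$.
A vertex $(p,q)$ of the alignment graph is represented by $[2p,2q]$.
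Each edge of weight $\omega$ leaving $(p,q)$ is represented by two lattice edges:
\begin{align*}
\text{an edge to $(p+1,q)$ by}\quad&[2p,2q]\xrightarrow{\,0\,}[2p+1,2q]\xrightarrow{\,\omega\,}[2p+2,2q],\\
\text{an edge to $(p,q+1)$ by}\quad&[2p,2q]\xrightarrow{\,\omega\,}[2p,2q+1]\xrightarrow{\,0\,}[2p,2q+2],\\
\text{an edge to $(p+1,q+1)$ by}\quad&[2p+1,2q]\xrightarrow{\,\omega\,}[2p+1,2q+1]\xrightarrow{\,0\,}[2p+2,2q+1].
\end{align*}
No lattice edge is listed twice.
The pair in the last line is entered and left through the zero-weight edges of the first two lines.
We also give weight $0$ to the edges $[p,2q]\to[p+1,2q]$ with $p\ge2n_1$ and $q\in[0..n_2]$, which extend the last row to level $N$.

The paths from $(0,0)$ to the lattice vertex $(N,2q)$ that use only these edges correspond to the paths from $(0,0)$ to $(n_1,q)$ in the alignment graph.
This correspondence preserves weights.
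All other lattice edges receive weight $2N\omega_{\max}+1$, where $\omega_{\max}$ bounds the absolute values of the original weights, so no shortest path to $(N,2q)$ uses them.
Every lattice weight is computable in constant time.
We apply \cref{thm:lattice} and translate its output on the fly.
\end{proof}

\begin{corollary}\label{cor:main}
For every constant $\eps>0$, the following can be computed deterministically in $\Oh(n^{2+\eps})$ time and $\Ot(\sqrt n)$ space, given read-only sequences $S$ and $T$ of length at most $n$:
\begin{enumerate}[(a)]
\item\label{it:ed} their (weighted) edit distance and an optimal alignment;
\item\label{it:lcs} a longest common subsequence;
\item\label{it:dtw} their DTW distance and their discrete Fr\'echet distance;
\item\label{it:pm} for every position $q$ of $T$, the smallest edit distance between $S$ and a substring of $T$ ending at $q$.
\end{enumerate}
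The same problems can also be solved in $n^2\cdot\phi$ time and $\sqrt n\cdot\phi$ space, where
$\phi=2^{\Oh((\log n)^{2/3}(\log\log n)^{1/3})}=n^{o(1)}$.
\end{corollary}
\begin{proof}
Part (\ref{it:ed}) is immediate from \cref{thm:main}.
For (\ref{it:lcs}), the diagonal edge into $(p,q)$ has weight $-1$ if $S[p]=T[q]$, and all other edges have weight $0$.
For DTW, every edge into $(p,q)$ with $p,q\ge1$ is weighted by the distance between $S[p]$ and $T[q]$, and the remaining edges have a prohibitively large weight.
For the discrete Fr\'echet distance, we replace each distance with $1$ if it exceeds a threshold and with $0$ otherwise, and we find the smallest threshold admitting a path of weight $0$ by a binary search with $\Oh(\log n)$ steps.
For (\ref{it:pm}), we use the graph of (\ref{it:ed}) with zero weights on the edges $(0,q-1)\to(0,q)$; the answers are then the distances to the last row~\cite{Sellers}.

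A constant $h>1/\eps$ gives the first pair of bounds, and $h=\Theta((\log n/\log\log n)^{1/3})$ gives the second.
\end{proof}

\end{document}
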